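\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Affine vortices below the critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Affine vortices minimize the Yang--Mills--Higgs energy on the plane at the critical coupling. We determine the minimizers at every smaller coupling and in every degree, for the gauged linear $\sigma$-model of an arbitrary Grassmannian. They exist, and up to symmetries there is only one, the rotationally symmetric abelian vortex. For the Ginzburg--Landau functional this proves the variational form of the Jaffe--Taubes conjecture in the whole attractive regime.
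\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The vortex equation was discovered in the Ginzburg--Landau model of a superconductor, where it describes the states of least energy for one particular value of the coupling constant \cite{Bog, Taubes, JT}. Its extension to Hamiltonian group actions \cite{CGS, Mundet} underlies gauged Gromov--Witten theory. The solutions over the plane, called affine vortices, are the objects counted by the quantum Kirwan map \cite{Zil, Woodward, XuSteenrod}. They have been classified for large classes of K\"ahler targets \cite{XuU1, VW}, and Venugopalan and Xu \cite{VX} proved that the regular ones form a smooth manifold of the expected dimension.

This paper concerns the variational problem from which these moduli spaces come. When the potential term of the energy is multiplied by a constant $\lambda\neq 1$, the first order equation is lost. Vortices are then expected to attract each other if $\lambda<1$ and to repel if $\lambda>1$. In 1980 Jaffe and Taubes \cite[Chapter III]{JT} conjectured what replaces the moduli space in the abelian model (see also \cite{Riviere}). In variational form their conjectures say the following. For $\lambda<1$ the rotationally symmetric vortex is the only minimizer in each degree, up to translation and gauge. For $\lambda>1$ minimizers exist only in degrees $0$ and $\pm1$. We prove the first statement, together with its nonabelian generalization.

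We now fix the model. Let $1\leq k\leq N$, and let $K=U(k)$ act by left multiplication on the space $X$ of complex $k\times N$ matrices. All matrices are given the inner product $\langle \xi,\xi'\rangle=\Re\tr(\xi^*\xi')$. The moment map is $\mu(u)=\frac{\ii}{2}(1-uu^*)$, and the symplectic quotient is the Grassmannian of $k$-planes in $\C^N$. A gauged map is a pair $\bv=(u,a)$, where $u:\C\to X$ and $a$ is a $\mathfrak{u}(k)$-valued $1$-form, both of class $W^{1,2}_{\rm loc}$. Write $d_a=d+a=D_1dx_1+D_2dx_2$ and $F_a=[D_1,D_2]$. The energy at coupling $\lambda>0$ is
\[
E_\lambda(\bv)=\frac12\int_\C\Big(|d_au|^2+|F_a|^2+\lambda|\mu(u)|^2\Big).
\]
For $k=N=1$ this is the Ginzburg--Landau functional. If the energy is finite, the degree of $\bv$ is its normalized equivariant symplectic area
\begin{equation}\label{degree}
\deg \bv=\frac1\pi\int_\C\Big(\langle \ii D_1u,D_2u\rangle-\langle \mu(u),F_a\rangle\Big).
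\end{equation}
This is the usual vortex number when $k=N=1$. In general it measures the class of $\bv$ in $H_2^K(X;\mathbb{Z})\simeq\mathbb{Z}$. Complex conjugation reverses the degree, so we only consider positive degrees.

The {\it symmetric $n$-vortex} $\bv_n=(u_n,a_n)$ is the gauged map
\begin{equation}\label{vn}
u_n=\Big({\rm diag}\big(f_n(r)e^{\ii n\theta},1,\ldots,1\big)\ \Big|\ 0\Big),\qquad
a_n={\rm diag}\big(-\ii(n-c_n(r))\,d\theta,0,\ldots,0\big).
\end{equation}
Here the functions $f_n\geq 0$ and $c_n$, with $c_n(0)=n$, minimize $E_\lambda$ among gauged maps of this form. They are unique by Proposition \ref{radial}. We denote the energy of $\bv_n$ by $m_n(\lambda)$. It does not depend on $k$ or $N$.

\begin{theorem}\label{main}
Let $0<\lambda<1$, let $1\leq k\leq N$, and let $n$ be a positive integer.
\begin{enumerate}
\item Every gauged map $\bv$ of finite energy and degree $n$ satisfies $E_\lambda(\bv)\geq m_n(\lambda)$.
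\item Equality holds if and only if $\bv$ is obtained from $\bv_n$ by a translation, a gauge transformation, and right multiplication by an element of $U(N)$.
\end{enumerate}
\end{theorem}

At $\lambda=1$ the minimizers are the affine vortices of degree $n$, and the dimension formula of \cite{Zil, VX} gives $2k(N-k)+2Nn$ for their moduli space. By the theorem, for every $\lambda<1$ this space is replaced by
\[
\C\times U(N)/\big(U(1)\times U(k-1)\times U(N-k)\big),
\]
whatever the value of $n$. Two consequences are the binding of vortices and a sharp bound on the moduli space of affine vortices itself.

\begin{cor}\label{cor}\hfill
\begin{enumerate}
\item If $0<\lambda<1$, then $m_{n+n'}(\lambda)<m_n(\lambda)+m_{n'}(\lambda)$ for all $n,n'\geq1$.
\item Among all affine vortices of degree $n$ in $X$, the norm $\|\mu(u)\|_{L^2}$ is maximal at the symmetric $n$-vortex with $\lambda=1$.
\end{enumerate}
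\end{cor}

Symmetric vortices were constructed by Plohr \cite{Plohr} and Berger--Chen \cite{BC}, and their uniqueness for large $\lambda$ was proved in \cite{ABG}. Numerical evidence for the conjectures goes back to Jacobs--Rebbi \cite{JR}. The closest earlier result is due to Gustafson and Sigal \cite{GS}. They proved that the abelian symmetric $n$-vortex is linearly stable if $\lambda<1$ or $n=1$, and unstable if $\lambda>1$ and $n\geq2$. Their theorem concerns small perturbations of $\bv_n$, whereas Theorem \ref{main} compares $\bv_n$ with all configurations, including those with many separate vortices and antivortices. Rivi\`ere \cite{Riviere} settled the minimization problem for sufficiently large $\lambda$, and Stuart \cite{Stuart} studied $\lambda$ near $1$ by perturbation from the moduli space. The cases $N>1$ are known to physicists as semilocal and nonabelian vortices, and their stability and interactions were studied in \cite{Hindmarsh, AEV}. We know of no earlier proof of global minimality throughout the range $0<\lambda<1$, even for $k=N=1$.

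\begin{remark}
Direct symmetrization does not work, because the phase of $u$ and the connection cannot be rearranged. We first remove them, using a family of equivariantly closed forms indexed by a function $h$ of one variable. This bounds the energy from below by a scalar functional of the singular values of $u$, and these can be rearranged into one radial function $f$. The function $h$ is then chosen depending on $f$. With this choice $f$ becomes a subsolution of an inhomogeneous affine vortex equation. Finally we solve that equation, and show that the solution has a more concentrated moment map than the subsolution. For $\lambda<1$ concentration lowers the energy. The last step is in the spirit of the comparison theorems of Talenti \cite{Talenti} and V\'azquez \cite{Vazquez} for scalar equations.
\end{remark}

\begin{remark}
For $N>k$ the remaining range $\lambda>1$ is elementary (cf.\ \cite{Hindmarsh}). By \eqref{bogomolny} below the energy is at least $\pi n$. This value is approached by dilating a holomorphic sphere of degree $n$ in the Grassmannian, lifted to $\mu^{-1}(0)$. It is not attained, since a minimizer would have $\mu(u)=0$ and $F_a=0$, and would be a bounded holomorphic map in a suitable gauge. So for $N>k$ the minimization problem is now solved for all $\lambda$. We do not treat $\lambda>1$ when $N=k$, which contains the repulsive half of the Jaffe--Taubes conjectures. Nor do we classify critical points which are not minimizers.
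\end{remark}

Section \ref{sec2} collects the energy identities and the facts about rearrangement that we use. In Section \ref{sec3} we state three propositions and deduce Theorem \ref{main} and Corollary \ref{cor} from them. The propositions are proved in Sections \ref{sec4}--\ref{sec6}.

\section{Preliminaries}\label{sec2}

We write $z=x_1+\ii x_2=re^{\ii\theta}$ and $t^+=\max\{t,0\}$. Functions of $r$ are also regarded as functions on $\C$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\C)$, and $|A|$ denotes the area of a set $A\subset\C$.

\subsection{Gauged maps}

A gauge transformation is a map $g:\C\to K$ of class $W^{2,2}_{\rm loc}$. It acts by $g\cdot(u,a)=(gu,\,gag^{-1}-dg\,g^{-1})$. The energy and the degree are invariant under gauge transformations, translations and the right action of $U(N)$. Completing squares gives Bogomolny's identity
\begin{equation}\label{bogomolny}
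E_\lambda(\bv)=\pi\deg\bv+\frac12\|D_1u+\ii D_2u\|^2+\frac12\|F_a+\mu(u)\|^2-\frac{1-\lambda}{2}\|\mu(u)\|^2 .
\end{equation}
An affine vortex is a gauged map of finite energy which satisfies $D_1u+\ii D_2u=0$ and $F_a+\mu(u)=0$.

Let $0\leq\rho_1\leq\cdots\leq\rho_k$ be the singular values of $u$, so that $\rho_p^2$ are the eigenvalues of $uu^*$. They are gauge invariant. They are Lipschitz functions of $u$, hence of class $W^{1,2}_{\rm loc}$. Moreover
\[
4|\mu(u)|^2=\sum_{p=1}^k(1-\rho_p^2)^2 .
\]
We will use the standard fact that the gradient of a Sobolev function vanishes almost everywhere on the preimage of a null set.

\subsection{Symmetric pairs}

For functions $f,c$ of $r$, put
\[
w=1-f^2,\qquad B=-c'/r,
\]
and define $\mc E_\lambda=\mc K+\mc M+\mc V$, where
\[
\mc K(f,c)=\frac12\int_\C\Big(f'^2+\frac{c^2f^2}{r^2}\Big),\qquad \mc M(f,c)=\frac12\|B\|^2,\qquad \mc V(f,c)=\frac\lambda8\|w\|^2 .
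\]
This is the energy of the gauged map built from $(f,c)$ as in \eqref{vn}. Let $\mc P_n$ be the set of pairs $(f,c)$, locally absolutely continuous on $(0,\infty)$, such that $f\geq0$, $c(0+)=n$ and $\mc E_\lambda(f,c)<\infty$. It is nonempty and independent of $\lambda$.

\begin{lemma}\label{radialbog}
If $(f,c)\in\mc P_n$, then $f(0+)=0$ and $f(\infty)=1$. The corresponding integral \eqref{degree} equals $n$, and
\begin{equation}\label{radbog}
\mc E_\lambda(f,c)=\pi n+\frac12\Big\|f'-\frac{cf}{r}\Big\|^2+\frac12\Big\|\frac w2-B\Big\|^2-\frac{1-\lambda}{8}\|w\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Near $0$ both $rf'^2$ and $f^2/r$ are integrable with respect to $dr$. Hence so is $(f^2)'$, and $f^2$ has a limit, which must be $0$. Since $|1-f|\leq|w|$, the radial function $1-f$ lies in $W^{1,2}(\C)$ and tends to $0$ at infinity. The derivative $(cw)'$ is integrable on $(0,\infty)$, so $cw$ has a limit at infinity. This limit is $0$, because $\int_1^\infty c^2\,dr/r<\infty$. Therefore
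\[
\int_\C\Big(\frac{cff'}{r}+\frac{Bw}{2}\Big)=-\pi\int_0^\infty(cw)'\,dr=\pi n .
\]
Both remaining assertions follow.
\end{proof}

\subsection{Rearrangement}

For a nonnegative $v\in W^{1,2}(\C)$ let $v^\#$ be its symmetric decreasing rearrangement. The P\'olya--Szeg\H{o} inequality says that $\|\nabla v^\#\|\leq\|\nabla v\|$. We also need the theorem of Brothers and Ziemer \cite{BZ} (see \cite{BF} for functions without compact support). It states that if equality holds and
\[
\big|\{\nabla v^\#=0\}\cap\{0<v^\#<\operatorname{ess\,sup} v\}\big|=0,
\]
then $v$ is a translate of $v^\#$. Both results extend to several functions.

\begin{lemma}\label{ps}
Let $v_1,\ldots,v_k\in W^{1,2}(\C)$ be nonnegative. Let $v$ be the radial nonincreasing function with $|\{v>t\}|=\sum_p|\{v_p>t\}|$ for all $t>0$. Then $v\in W^{1,2}(\C)$ and
\[
\|\nabla v\|^2\leq\sum_p\|\nabla v_p\|^2 .
\]
If equality holds and $v'(r)<0$ for almost all $r$, then one of the $v_p$ is a translate of $v$ and the others vanish.
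\end{lemma}

\begin{proof}
For $\epsilon>0$ the functions $(v_p^\#-\epsilon)^+$ have compact support. Translate them far apart and let $V$ be their sum. Then $V^\#=(v-\epsilon)^+$, so
\begin{equation}\label{pschain}
\|\nabla(v-\epsilon)^+\|^2\leq\|\nabla V\|^2\leq\sum_p\|\nabla(v_p-\epsilon)^+\|^2 .
\end{equation}
Letting $\epsilon\to0$ proves the inequality.

Suppose that equality holds. The inequality also applies to the functions $\min\{v_p,\epsilon\}$, and adding it to \eqref{pschain} shows that equality holds in \eqref{pschain}. By the Brothers--Ziemer theorem $\{V>0\}$ is a single disk or is empty. As $\epsilon$ is arbitrary, only one $v_p$ is nonzero. Now apply the same theorem to this function.
\end{proof}

\section{Proof of Main Theorem}\label{sec3}

The first ingredient describes the symmetric problem. The existence statement is classical \cite{Plohr, BC}, and the inequality \eqref{sign} appears in \cite{GS}. We give a full proof in Section \ref{sec4}, since we need uniqueness for all $\lambda$ and $n$.

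\begin{prop}\label{radial}
For every $\lambda>0$ the functional $\mc E_\lambda$ has a unique minimizer $(f_n,c_n)$ in $\mc P_n$. Every minimizing sequence converges to it locally uniformly on $(0,\infty)$, and the values of $\mc K$, $\mc M$ and $\mc V$ converge. The minimizer is smooth on $(0,\infty)$, with $0<f_n<1$ and $0<c_n<n$. The function $B_n=-c_n'/r$ is bounded, decreases to $0$, and satisfies
\begin{equation}\label{london}
B_n'=-c_nf_n^2/r .
\end{equation}
If $\lambda<1$, then
\begin{equation}\label{sign}
f_n'>c_nf_n/r\quad\text{for all }r>0.
\end{equation}
\end{prop}

Since $B_n$ is bounded, the form $a_n$ in \eqref{vn} is Lipschitz. So $\bv_n$ is a gauged map in our sense. It has degree $n$ by Lemma \ref{radialbog}.

\begin{defn}
A function $h:[0,\infty)\to\mathbb{R}$ is {\bf admissible} if it is Lipschitz with constant $\frac12$ and vanishes on $[1,\infty)$. For admissible $h$, and for $\rho:\C\to[0,\infty)$ with $\nabla\rho$ and $1-\rho^2$ in $L^2$, set
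\begin{equation}\label{Sh}
\mc S_h(\rho)=\frac12\int_\C\Big(\big(1-4h'(\rho^2)^2\big)|\nabla\rho|^2-h(\rho^2)^2+\frac\lambda4(1-\rho^2)^2\Big).
\end{equation}
\end{defn}

The first term of the integrand is understood to be $0$ where $\nabla\rho=0$. It is then defined almost everywhere and nonnegative. The second term is integrable because $|h(s)|\leq\frac12|1-s|$.

The next proposition removes the gauge field. It is proved in Section \ref{sec5}. We use the Hodge star with $*dx_1=dx_2$, so that $*dr=r\,d\theta$.

\begin{prop}\label{calibration}
Let $\bv=(u,a)$ have finite energy and degree $n$, and let $h$ be admissible.
\begin{enumerate}
\item We have $\nabla\rho_p\in L^2$ for all $p$, and
\begin{equation}\label{calib}
E_\lambda(\bv)\geq2\pi n\,h(0)+\sum_{p=1}^k\mc S_h(\rho_p).
\end{equation}
\item Suppose that equality holds in \eqref{calib}, and that $h$ is smooth on $(0,1)$ with $|h'|<\frac12$ there. Suppose also that $0<\rho_1<1$ and $\rho_2=\cdots=\rho_k=1$ almost everywhere. Let $\Pi$ be the orthogonal projection of $\C^N$ onto the eigenline of $u^*u$ with eigenvalue $\rho_1^2$. Then almost everywhere
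\[
d_au=\rho_1^{-1}\big(d\rho_1-2\ii\,h'(\rho_1^2)*d\rho_1\big)\,u\Pi .
\]
\end{enumerate}
\end{prop}

The third proposition turns a radial function back into a gauged map. It is proved in Section \ref{sec6}.

\begin{prop}\label{comparison}
Let $0<\lambda<1$. Let $f:(0,\infty)\to[0,1]$ be nondecreasing and locally absolutely continuous, with $f'$ and $1-f^2$ in $L^2(\C)$. For every $\epsilon>0$ there exist an admissible $h$ and a pair $(\tilde f,\tilde c)\in\mc P_n$ such that
\[
\mc E_\lambda(\tilde f,\tilde c)+\frac{1-\lambda}{16}\|\tilde f^2-f^2\|^2\leq2\pi n\,h(0)+\mc S_h(f)+\epsilon .
\]
\end{prop}

\subsection{The lower bound}

Let $\bv$ have finite energy and degree $n$. Let $f:(0,\infty)\to[0,1]$ be the nondecreasing function with
\[
|\{f<t\}|=\sum_p|\{\rho_p<t\}|,\qquad 0<t<1 .
\]
Lemma \ref{ps}, applied to the functions $(1-\rho_p)^+$, shows that $1-f\in W^{1,2}(\C)$. So $f$ satisfies the hypotheses of Proposition \ref{comparison}.

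Given an admissible $h$, define
\[
\Gamma(t)=\int_{\min\{t,1\}}^1\big(1-4h'(\tau^2)^2\big)^{1/2}d\tau .
\]
This function is Lipschitz and nonincreasing. Lemma \ref{ps}, applied to $v_p=\Gamma(\rho_p)$ and $v=\Gamma(f)$, compares the gradient terms of \eqref{Sh}. The other two terms, integrated over the sets $\{\rho_p<1\}$ and summed over $p$, are unchanged by the rearrangement. On $\{\rho_p\geq1\}$ the function $h(\rho_p^2)$ vanishes. Hence
\begin{equation}\label{rearr}
\sum_p\mc S_h(\rho_p)\geq\mc S_h(f)+\frac\lambda8\sum_p\|(\rho_p^2-1)^+\|^2 .
\end{equation}
Combining \eqref{calib}, \eqref{rearr} and Proposition \ref{comparison}, we obtain for each $j\geq1$ a pair $(\tilde f_j,\tilde c_j)\in\mc P_n$ with
\begin{equation}\label{chain}
\mc E_\lambda(\tilde f_j,\tilde c_j)+\frac{1-\lambda}{16}\|\tilde f_j^2-f^2\|^2\leq E_\lambda(\bv)+\frac1j .
\end{equation}
The first term is at least $m_n(\lambda)$. This proves part (1) of Theorem \ref{main}.

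\subsection{The case of equality}

The ``if'' statement in part (2) is clear. Conversely, suppose that $E_\lambda(\bv)=m_n(\lambda)$. By \eqref{chain}, the pairs $(\tilde f_j,\tilde c_j)$ form a minimizing sequence and $\|\tilde f_j^2-f^2\|\to0$. Proposition \ref{radial} then gives $f=f_n$.

By \eqref{sign}, $f_n^2$ is a diffeomorphism from $(0,\infty)$ onto $(0,1)$. Define $h$ on $(0,1)$ by $h(f_n^2)=B_n$. Extend it continuously to $0$, and by zero to $[1,\infty)$. By \eqref{london} and \eqref{sign},
\begin{equation}\label{hprime}
-2h'(f_n^2)=\frac{c_nf_n}{rf_n'}\in(0,1),
\end{equation}
so $h$ is admissible. Again by \eqref{london},
\[
\int_\C\Big(\frac{c_n^2f_n^2}{r^2}+B_n^2\Big)=-2\pi\int_0^\infty(c_nB_n)'\,dr=2\pi n\,h(0).
\]
It follows that $2\pi n\,h(0)+\mc S_h(f_n)=m_n(\lambda)$. So for this $h$, equality holds in \eqref{calib} and in the application of Lemma \ref{ps}, and the last sum in \eqref{rearr} vanishes. Thus $\rho_p\leq1$ for all $p$. By \eqref{hprime} the function $\Gamma$ is strictly decreasing on $[0,1]$, and $\Gamma(f_n)$ has negative derivative. Lemma \ref{ps} shows that, after a translation,
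\[
\rho_1=f_n(|z|),\qquad \rho_2=\cdots=\rho_k=1 .
\]
Now part (2) of Proposition \ref{calibration} and \eqref{hprime} give the first order equation
\begin{equation}\label{first}
d_au=\Big(\frac{f_n'}{f_n}\,dr+\ii c_n\,d\theta\Big)u\Pi .
\end{equation}

It remains to integrate \eqref{first}. On $\C\smallsetminus\{0\}$ write $Q=u^*u=f_n^2\Pi+\Pi'$, where $\Pi'$ is the projection onto the eigenspace with eigenvalue $1$. Equation \eqref{first} gives
\[
dQ=(d_au)^*u+u^*d_au=d(f_n^2)\,\Pi .
\]
Hence $d(Q-Q^2)=d(f_n^2-f_n^4)\,\Pi$. Since $Q-Q^2=(f_n^2-f_n^4)\Pi$, we get $d\Pi=0$, and then $d\Pi'=0$. After right multiplication by a constant unitary matrix we may therefore assume that $u^*u=u_n^*u_n$.

On $\C\smallsetminus\{0\}$ the map $g=uu_n^*(u_nu_n^*)^{-1}$ is then unitary, of class $W^{1,2}_{\rm loc}$, and satisfies $u=gu_n$. Both $\bv$ and $\bv_n$ solve \eqref{first} with the same $\Pi$. Therefore $(dg+ag-ga_n)u_n=0$. As $u_n$ has rank $k$ away from the origin,
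\[
dg=ga_n-ag .
\]
Since $g$ is bounded, this equation holds across the origin in the sense of distributions. It shows first that $g\in W^{1,4}_{\rm loc}$, and then that $g\in W^{2,2}_{\rm loc}$. Thus $\bv=g\cdot\bv_n$, and Theorem \ref{main} is proved. \qed

\subsection{Proof of Corollary \ref{cor}}

For part (1), take $k=N=2$ and let $\bv$ be the direct sum of the abelian symmetric vortices of degrees $n$ and $n'$. It has degree $n+n'$ and energy $m_n(\lambda)+m_{n'}(\lambda)$. Both of its singular values are less than $1$, so by Theorem \ref{main} it is not a minimizer.

For part (2), let $\bv$ be an affine vortex of degree $n$. Let $P_\lambda$ be the minimizer of $\mc E_\lambda$, and let $w_\lambda$ be the corresponding function $1-f^2$. For $\lambda<1$, Theorem \ref{main} and the identities \eqref{bogomolny} and \eqref{radbog} give
\[
\pi n-\frac{1-\lambda}2\|\mu(u)\|^2=E_\lambda(\bv)\geq m_n(\lambda)\geq\pi n-\frac{1-\lambda}{8}\|w_\lambda\|^2 .
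\]
So $\|\mu(u)\|\leq\frac12\|w_\lambda\|$. We also have $\mc E_1(P_\lambda)\leq m_n(\lambda)/\lambda\leq\pi n/\lambda$, while $\mc E_1\geq\pi n$ on $\mc P_n$. Hence $P_1$ is an affine vortex, and the $P_\lambda$ form a minimizing family for $\mc E_1$ as $\lambda\uparrow1$. By Proposition \ref{radial}, $\|w_\lambda\|\to\|w_1\|$, which proves the claim. \qed

\section{Proof of Proposition \ref{radial}}\label{sec4}

\subsection{Existence and basic properties}

A minimizing sequence is bounded in $W^{1,2}$ on compact subintervals of $(0,\infty)$. By the Cauchy--Schwarz inequality it satisfies $|c(r)-n|\leq Cr$ with a uniform constant. So a subsequence converges locally uniformly to a pair in $\mc P_n$. Each of $\mc K,\mc M,\mc V$ is lower semicontinuous along this subsequence. Hence the limit is a minimizer, and all three terms converge. Convergence of the whole sequence will follow from uniqueness.

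Let $(f,c)$ be any minimizer. The functional is unchanged when $f$ is replaced by $|f|$, so the constraint $f\geq0$ does not affect the Euler--Lagrange equations. They are
\begin{equation}\label{EL}
f''+\frac{f'}r=\frac{c^2}{r^2}f-\frac\lambda2wf,\qquad B'=-\frac{cf^2}{r},
\end{equation}
and their solutions are smooth. A nonnegative solution of a linear second order equation is either positive or identically zero, so $f>0$. The same argument applies to the minimizer $(f,|c|)$ and gives $c>0$. Comparison with $\min\{f,1\}$ shows that $f\leq1$. If $f=1$ at some point, then $f''>0$ there by \eqref{EL}, which is impossible at a maximum. Thus $f<1$.

By \eqref{EL} the function $B$ is strictly decreasing. As it lies in $L^2(\C)$, it is positive and tends to $0$. In particular $c<n$. Finally $B$ is bounded, because $f^2/r$ is integrable near $0$.

\subsection{Uniqueness}

Let $P_1=(f_1,c_1)$ and $P_2=(f_2,c_2)$ be minimizers. Fix $s>1$ and put $P=(f,c)=(f_2(s\,\cdot),c_2(s\,\cdot))$. By scaling, $P$ minimizes
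\[
\mc E^s=\mc K+s^{-2}\mc M+s^2\mc V
\]
on $\mc P_n$. Define
\[
P^+=(\max\{f_1,f\},\min\{c_1,c\}),\qquad P^-=(\min\{f_1,f\},\max\{c_1,c\}).
\]
Then $\mc E_\lambda(P^+)+\mc E_\lambda(P^-)\leq\mc E_\lambda(P_1)+\mc E_\lambda(P)$. Indeed, the two sides differ only in the term $c^2f^2/r^2$, and on the left the larger value of $f$ is paired with the smaller value of $c$. Since $P_1$ is a minimizer, we obtain $\mc E_\lambda(P^+)\leq\mc E_\lambda(P)$.

Let $B=-c'/r$ and $\chi=(c-c_1)^+$. Then $0\leq\chi\leq n$ and $\chi(0+)=0$, while $B$ is bounded and decreases to $0$. By convexity and integration by parts,
\[
\mc M(P^+)-\mc M(P)\geq2\pi\int_0^\infty B\chi'\,dr=-2\pi\int_0^\infty B'\chi\,dr\geq0 .
\]
We also have $\mc E^s(P^+)\geq\mc E^s(P)$ and
\[
\mc E_\lambda=\mc E^s+(1-s^{-2})\mc M-(s^2-1)\mc V .
\]
Together these force $\mc V(P^+)\geq\mc V(P)$. Since $f\leq\max\{f_1,f\}<1$, this means that $f_1(r)\leq f_2(sr)$ for all $r$. Letting $s\downarrow1$ and exchanging the two minimizers gives $f_1=f_2$. Then $c_1=c_2$, because $\mc E_\lambda$ is strictly convex in $c$.

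\subsection{The inequality \eqref{sign}}

Let $\lambda<1$ and let $(f,c)$ be the minimizer. Put
\[
\eta=f'-\frac{cf}{r},\qquad Z=B-\frac\lambda2w,\qquad J=r\exp\int_1^r\frac{c(s)}{s}\,ds .
\]
The equations \eqref{EL} become
\[
(J\eta)'=JfZ,\qquad Z'=\lambda f\eta-(1-\lambda)\frac{cf^2}{r}.
\]
Near $0$ the function $J$ is comparable to $r^{n+1}$, and $J\eta$ has a limit. The limit is $0$, because $\eta\in L^2(\C)$.

Suppose that $\eta(r_1)\leq0$ for some $r_1>0$. Then $J\eta$ attains its minimum over $(0,r_1]$ at some point $r_2$. There $\eta(r_2)\leq0$ and $Z(r_2)\leq0$, so $Z'(r_2)<0$. To the right of $r_2$, as long as $Z$ is negative, $J\eta$ decreases and therefore $Z'<0$. Hence $Z$ is negative and decreasing on $(r_2,\infty)$. This contradicts $Z(\infty)=0$. \qed

\section{Proof of Proposition \ref{calibration}}\label{sec5}

In this section $B=\ii F_a$, which is a Hermitian matrix, and $S=uu^*$. At a point of $\C$, choose a singular value decomposition of $u$. That is, choose unitary bases of $\C^k$ and $\C^N$ in which $u=({\rm diag}(\rho_1,\ldots,\rho_k)\,|\,0)$. Let
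\[
\xi^{pq}=\xi_1^{pq}dx_1+\xi_2^{pq}dx_2,\qquad 1\leq p\leq k,\quad 1\leq q\leq N,
\]
be the entries of $d_au$ in these bases. Put $s_q=\rho_q^2$ for $q\leq k$ and $s_q=0$ for $q>k$. For a smooth function $h$ let $h[s,s']$ be the divided difference, with $h[s,s]=h'(s)$. Define
\[
\ell_{pq}=-2h[s_p,s_q],\qquad
\Omega_h=\sum_{p,q}\ell_{pq}\langle\ii\xi_1^{pq},\xi_2^{pq}\rangle+\tr\big(h(S)B\big).
\]
For $h_1(s)=\frac12(1-s)$, the function $\Omega_{h_1}$ is the integrand of \eqref{degree}.

\subsection{A formula for the degree}

\begin{lemma}\label{null}
Let $h:[0,\infty)\to\mathbb{R}$ be smooth and Lipschitz, with $h(1)=0$. Then $\Omega_h$ is independent of the chosen bases, it is integrable, and
\[
\int_\C\Omega_h=2\pi n\,h(0).
\]
\end{lemma}

\begin{proof}
The statement is linear in $h$ and holds for $h_1$. So we may assume that $h(0)=0$ and write $h(s)=-s\kappa(s)$ with $\kappa$ smooth and bounded. The map $\Theta:X\to X$, $\Theta(u)=\kappa(uu^*)u$, is smooth and equivariant under $U(k)\times U(N)$. Consider the real $1$-form
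\[
\vartheta=\langle\ii\,\Theta(u),d_au\rangle .
\]
Suppose first that $\bv$ is smooth, and let $L$ be the derivative of $\Theta$ at $u$. By equivariance $d_a\Theta(u)=L(d_au)$. Since $[D_1,D_2]=-\ii B$,
\begin{equation}\label{dtheta}
*d\vartheta=\langle\ii LD_1u,D_2u\rangle-\langle\ii LD_2u,D_1u\rangle+\tr\big(h(S)B\big).
\end{equation}
In an eigenbasis of $S$, the derivative of $S\mapsto\kappa(S)$ multiplies the $(p,q)$ entry of a variation by $\kappa[s_p,s_q]$. The variation of $S$ in the direction $\xi\in X$ is $\xi u^*+u\xi^*$. Hence
\[
(L\xi)^{pq}=\big(\kappa(s_p)+s_q\,\kappa[s_p,s_q]\big)\xi^{pq}+\kappa[s_p,s_q]\,\rho_p\rho_q\,\overline{\xi^{qp}},
\]
where the last term is present only for $q\leq k$. The coefficient of $\xi^{pq}$ equals $-h[s_p,s_q]=\frac12\ell_{pq}$. The last term contributes
\[
\Re\Big(-\ii\sum_{p,q\leq k}\kappa[s_p,s_q]\,\rho_p\rho_q\,\xi_1^{qp}\xi_2^{pq}\Big)
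\]
to $\langle\ii LD_1u,D_2u\rangle$. This expression is symmetric in the indices $1$ and $2$, so it cancels in \eqref{dtheta}. Thus the right side of \eqref{dtheta} equals $\Omega_h$.

This computation is pointwise. It shows that $\Omega_h$ is a continuous function of $(u,d_au,B)$ which does not depend on the bases. The coefficients $\ell_{pq}$ are bounded, $h(S)$ is a Lipschitz function of $S$, and $|\Theta(u)|\leq C|u|$. If $(u,a)$ is approximated by smooth pairs in $W^{1,2}_{\rm loc}$, then $S$, $d_au$ and $B$ converge in $L^2_{\rm loc}$. So $\vartheta$ and $\Omega_h$ converge in $L^1_{\rm loc}$. Therefore $*d\vartheta=\Omega_h$ holds, in the sense of distributions, for every gauged map.

Since $h$ is Lipschitz and vanishes at $0$ and $1$, both $|h(s)|$ and $|h(s)|/\sqrt s$ are at most $C|1-s|$. Hence
\[
|\vartheta|\leq C|\mu(u)|\,|d_au|,\qquad |\Omega_h|\leq C\big(|d_au|^2+|\mu(u)|\,|F_a|\big).
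\]
Both functions are integrable. Testing against cut-off functions whose gradients tend uniformly to $0$ gives $\int_\C\Omega_h=0$.
\end{proof}

\subsection{The pointwise inequality}

We claim that at almost every point, for any choice of the bases and any maximal set $I\subset\{1,\ldots,k\}$ of indices with equal singular values,
\begin{equation}\label{cluster}
\sum_{p\in I}|\Re\xi^{pp}|^2=\sum_{p\in I}\Big(|d\rho_p|^2+|\Re\xi^{pp}-d\rho_p|^2\Big).
\end{equation}
Indeed, $d\rho_p=d\rho_q$ almost everywhere on $\{\rho_p=\rho_q\}$, and $d\rho_p=0$ almost everywhere on $\{\rho_p=0\}$. The second fact proves \eqref{cluster} when the common value is $0$. If it is positive, then $\sum_{p\in I}\rho_p$ is a smooth $K$-invariant function near the point $u(z)\in X$, with differential $\xi\mapsto\sum_{p\in I}\Re\xi^{pp}$. Sobolev functions are approximately differentiable almost everywhere, so the chain rule applies. It shows that $d\rho_p$ is the average of $\Re\xi^{qq}$ over $q\in I$, and \eqref{cluster} follows. In particular $\sum_p|d\rho_p|^2\leq|d_au|^2$, so $\nabla\rho_p\in L^2$.

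Let $h$ be smooth and admissible, so that $|\ell_{pq}|\leq1$. For a complex covector $\xi=\xi_1dx_1+\xi_2dx_2$ and a real number $\ell$ we have
\[
|\xi|^2-2\ell\langle\ii\xi_1,\xi_2\rangle=(1-\ell^2)|\Re\xi|^2+|\Im\xi-\ell*\Re\xi|^2,
\]
and also
\[
|\xi|^2-2\ell\langle\ii\xi_1,\xi_2\rangle\geq(1-|\ell|)|\xi|^2 .
\]
We use the first formula for the diagonal entries of $d_au$ and the second for the others. For the curvature we use
\[
|B|^2-2\tr\big(h(S)B\big)\geq-\sum_{p=1}^k h(s_p)^2 .
\]
Let $\mc R_h$ be the energy density of $\bv$, minus $\Omega_h$, minus the integrands of all the $\mc S_h(\rho_p)$. The number $\ell_{pp}=-2h'(s_p)$ is constant on each set $I$ above. So \eqref{cluster} gives, almost everywhere,
\begin{multline}\label{remainder}
2\mc R_h\geq\sum_{p\neq q}(1-|\ell_{pq}|)|\xi^{pq}|^2\\
+\sum_p\Big((1-\ell_{pp}^2)|\Re\xi^{pp}-d\rho_p|^2+|\Im\xi^{pp}-\ell_{pp}*\Re\xi^{pp}|^2\Big)\geq0 .
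\end{multline}
By Lemma \ref{null},
\begin{equation}\label{identity}
E_\lambda(\bv)=2\pi n\,h(0)+\sum_p\mc S_h(\rho_p)+\int_\C\mc R_h .
\end{equation}

\subsection{Conclusion}

Let $h$ be any admissible function. Put
\[
h_j(s)=\int_0^1h(s+t/j)\,\varphi(t)\,dt,
\]
where $\varphi\geq0$ is smooth, supported in $(0,1)$, and has integral $1$. The functions $h_j$ are smooth and admissible. They converge uniformly to $h$, and $h_j'\to h'$ almost everywhere. By dominated convergence $\mc S_{h_j}(\rho_p)\to\mc S_h(\rho_p)$. So \eqref{identity} proves part (1).

Under the hypotheses of part (2), \eqref{identity} gives $\int_\C\mc R_{h_j}\to0$. After passing to a subsequence, $\mc R_{h_j}\to0$ almost everywhere. At almost every point $s_p\in\{\rho_1^2,1\}$ and $s_q\in\{0,\rho_1^2,1\}$. If $s_p=s_q=1$, the coefficient $\ell_{pq}$ of $h_j$ is $0$. In all other cases it converges to $-2h[s_p,s_q]$, which lies in $(-1,1)$. Passing to the limit in \eqref{remainder}, we find that $\xi^{pq}=0$ unless $p=q=1$, and that
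\[
\xi^{11}=d\rho_1-2\ii\,h'(\rho_1^2)*d\rho_1 .
\]
In the chosen bases the only nonzero entry of $u\Pi$ is the entry $\rho_1$ in position $(1,1)$. This proves part (2). \qed

\section{Proof of Proposition \ref{comparison}}\label{sec6}

Until Subsection \ref{trunc} we assume in addition that
\begin{equation}\label{extra}
f(0):=f(0+)>0,\qquad f=1\ \text{ on }[R,\infty)\ \text{ for some }R>0 .
\end{equation}
Being monotone and bounded, $f$ is then absolutely continuous on $[0,R]$. As before, $w=1-f^2$.

\subsection{The choice of $h$}

For $B_0\in\mathbb{R}$ consider the following equation for $B\in C^0([0,R])$:
\begin{equation}\label{volterra}
B(r)=B_0-\int_0^rf\min\Big\{f',\frac{c^+f}{s}\Big\}\,ds,\qquad\text{where }\ c(r)=n-\int_0^rsB(s)\,ds .
\end{equation}
If $B$ is changed by $\Delta$, the right side changes at $r$ by at most $\int_0^r\frac s2\sup_{[0,s]}|\Delta|\,ds$. So Picard iteration gives a unique solution, which depends continuously on $B_0$. The solution is nonincreasing, and
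\[
0\leq B_0-B(R)\leq\int_0^Rff'\,dr\leq\frac12 .
\]
Hence we can choose $B_0\in[0,\frac12]$ with $B(R)=0$. Then $0\leq B\leq\frac12$ and $c$ is nonincreasing. If $c$ vanishes at some point, then $B$ is constant from there on, hence zero, and $c$ remains zero. Thus $0\leq c\leq n$. For $r\geq R$ put $B=0$ and $c=c(R)$.

Define
\begin{equation}\label{errors}
\eta=\Big(f'-\frac{cf}{r}\Big)^+,\qquad y=\frac w2-B .
\end{equation}
Both functions vanish for $r\geq R$, and $0\leq\eta\leq f'$. By \eqref{volterra},
\[
B'=-f(f'-\eta),\qquad y'=-f\eta .
\]
In particular $0\leq-B'\leq\frac12(f^2)'$. So $B=h(f^2)$ for a function $h$ on $[f(0)^2,1]$ which is Lipschitz with constant $\frac12$ and vanishes at $1$. Extend $h$ with slope $-\frac12$ to $[0,f(0)^2]$, and by zero to $[1,\infty)$. Then $h$ is admissible, and $h(0)+y(0)=\frac12$.

\begin{lemma}\label{value}
With this choice of $h$,
\[
2\pi n\,h(0)+\mc S_h(f)=\pi n+\frac12\|\eta\|^2+\frac12\|y\|^2-\frac{1-\lambda}{8}\|w\|^2 .
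\]
\end{lemma}

\begin{proof}
By the chain rule, $4h'(f^2)^2f'^2=(f'-\eta)^2$. Since $\eta f'=\eta^2+\eta cf/r$,
\[
\frac12\big(1-4h'(f^2)^2\big)f'^2=\eta f'-\frac12\eta^2=\frac12\eta^2+\frac{cf\eta}{r}.
\]
Integration by parts gives
\[
\int_\C\frac{cf\eta}{r}=-2\pi\int_0^Rcy'\,dr=2\pi n\,y(0)-\int_\C By .
\]
Finally, $-By-\frac12B^2=\frac12y^2-\frac18w^2$. Substituting these formulas in \eqref{Sh} proves the lemma.
\end{proof}

The formula of Lemma \ref{value} has the same form as \eqref{radbog}. However, it omits the negative part of $f'-cf/r$. We now construct a pair in $\mc P_n$ for which that part is absent.

\subsection{The inhomogeneous vortex equation}

Put
\[
\zeta=\frac\eta f,\qquad\sigma=\Big(\frac cr-\frac{f'}{f}\Big)^+,\qquad\text{so that}\qquad\frac{f'}f=\frac cr+\zeta-\sigma .
\]
By \eqref{extra}, $\zeta$ is integrable with respect to $dr$. Also $0\leq\sigma\leq n/r$. Fix $r_0\in(0,R)$. For $\alpha\in\mathbb{R}$ consider, for $r\geq r_0$, the initial value problem
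\begin{equation}\label{system}
\left\{\begin{aligned}
\psi'&=\frac\delta r+\sigma-\zeta\big(1-e^{-2\psi^+}\big), &\qquad \psi(r_0)&=\alpha,\\
\delta'&=\frac r2f^2\big(e^{2\psi}-1\big), &\qquad \delta(r_0)&=0 .
\end{aligned}\right.
\end{equation}
The right side is locally Lipschitz in $(\psi,\delta)$, with locally integrable coefficients. So there is a unique maximal solution, and it depends continuously on $\alpha$. Set
\[
\tilde f=e^\psi f,\qquad \tilde c=c+\delta,\qquad \tilde w=1-\tilde f^2,\qquad \tilde B=-\tilde c'/r .
\]
Then \eqref{system} says that
\begin{equation}\label{inhom}
\tilde f'-\frac{\tilde c\tilde f}{r}=e^{-|\psi|}\eta,\qquad\frac{\tilde w}{2}-\tilde B=y .
\end{equation}
For $r\geq R$ this is the homogeneous vortex equation
\begin{equation}\label{hom}
\psi'=\frac{\tilde c}{r},\qquad\tilde c'=\frac r2\big(e^{2\psi}-1\big).
\end{equation}

\begin{lemma}\label{shoot}
For some $\alpha\leq0$ the solution of \eqref{system} exists on $[r_0,\infty)$, satisfies $\delta\leq0$, and $(\tilde f,\tilde c)$ has finite energy on $\{r\geq r_0\}$.
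\end{lemma}

\begin{proof}
The region $\{\psi>0,\ \delta>0\}$ is forward invariant, because in it $\delta'>0$ and $\psi'\geq-2\zeta\psi$. By \eqref{hom}, for $r\geq R$ the regions $\{\psi>0,\ \tilde c>0\}$ and $\{\psi<0,\ \tilde c<0\}$ are also forward invariant. Let $A_+$ be the set of $\alpha$ for which the solution enters the first region at some $r$, or the second at some $r\geq R$. Let $A_-$ be the set of $\alpha$ for which it enters the third region at some $r\geq R$. These two sets are open. They are disjoint, since the sign of $\psi$ is fixed once one of the regions has been entered. Clearly $(0,\infty)\subset A_+$.

On any interval $[r_0,r_1]$ on which $\delta\leq0$, the system gives
\begin{equation}\label{apriori}
\frac\delta r-\zeta\leq\psi'\leq\frac nr,\qquad\delta'\geq-\frac r2 .
\end{equation}
So the solution cannot blow up while $\delta\leq0$.

To see that $A_-$ is nonempty, choose $R'>R$ with $\int_R^{R'}\frac r2(1-e^{-2})\,dr>n$. Then choose $\alpha$ with $\alpha+n\log(R'/r_0)<-1$. As long as $\psi<0$, the function $\delta$ decreases from $0$ and \eqref{apriori} holds. Hence the solution exists on $[r_0,R']$, with $\psi<-1$ there. It follows that $\tilde c(R')\leq n+\delta(R')<0$, so $\alpha\in A_-$.

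Since $\mathbb{R}$ is connected, there is an $\alpha$ outside $A_+\cup A_-$, and necessarily $\alpha\leq0$. Suppose that $\delta$ were positive somewhere. As $\delta$ is $C^1$ and $\delta(r_0)=0$, there would be a point with $\delta>0$ and $\delta'>0$. At that point $\psi>0$, which contradicts $\alpha\notin A_+$. Thus $\delta\leq0$, and the solution is global.

For $r\geq R$ we have $\psi\tilde c\leq0$. By \eqref{hom}, $(\psi^2)'\leq0$ there, so $\psi$ is bounded. Moreover
\[
(\psi\tilde c)'=\frac{\tilde c^2}{r}+\frac r2\psi\big(e^{2\psi}-1\big).
\]
Both terms on the right are nonnegative, and $\psi\tilde c$ is bounded above. So both are integrable on $[R,\infty)$. As $\psi$ is bounded, $\tilde c/r$ and $\tilde w$ lie in $L^2(\{r\geq R\})$. In this region $\tilde f'=\tilde c\tilde f/r$ and $\tilde B=\tilde w/2$, so the energy is finite.
\end{proof}

Take this solution, and extend it to $(0,r_0]$ by
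\[
\tilde c=c,\qquad\tilde f(r)=\tilde f(r_0)\exp\Big(-\int_r^{r_0}\frac{c(s)}{s}\,ds\Big).
\]
Since $\alpha\leq0$, we have $0<\tilde f\leq1$ on this interval. Also $\tilde f=O(r^n)$, because $n-c=O(r^2)$. Therefore $(\tilde f,\tilde c)\in\mc P_n$. On $(0,r_0]$ we have $\tilde f'=\tilde c\tilde f/r$ and $|\tilde w/2-\tilde B|\leq\frac12$. So \eqref{radbog} and \eqref{inhom} give
\begin{equation}\label{upper}
\mc E_\lambda(\tilde f,\tilde c)\leq\pi n+\frac12\|\eta\|^2+\frac12\|y\|^2-\frac{1-\lambda}8\|\tilde w\|^2+\frac{\pi r_0^2}{8}.
\end{equation}

\subsection{Comparison of the moment maps}

For $r\geq r_0$ we have $r(\tilde w-w)=-2\delta'$. Recall that $\delta\leq0$ and $w'\leq0$, and that $\delta(r_0)=w(R)=0$. Hence
\[
\int_{\{r\geq r_0\}}(\tilde w-w)\,w=-4\pi\int_{r_0}^R\delta'w\,dr=4\pi\int_{r_0}^R\delta w'\,dr\geq0 .
\]
The disk $\{r<r_0\}$ contributes at least $-\pi r_0^2$ to the integral of $(\tilde w-w)w$. Therefore
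\[
\|\tilde w\|^2\geq\|w\|^2+\|\tilde w-w\|^2-2\pi r_0^2 .
\]
We insert this in \eqref{upper}, which is where the hypothesis $\lambda<1$ is used. With Lemma \ref{value} we obtain
\begin{equation}\label{special}
\mc E_\lambda(\tilde f,\tilde c)+\frac{1-\lambda}{8}\|\tilde f^2-f^2\|^2\leq2\pi n\,h(0)+\mc S_h(f)+\pi r_0^2 .
\end{equation}

\subsection{Removal of the assumption \eqref{extra}}\label{trunc}

Let $f$ be as in the proposition. For $0<\tau<1$ define $f_\tau\geq0$ by
\[
f_\tau^2=\min\{f^2+\tau,1\}.
\]
Since $f(\infty)=1$, the function $f_\tau$ satisfies \eqref{extra}. Moreover $0\leq f_\tau'\leq f'$ and $0\leq 1-f_\tau^2\leq1-f^2$. Let $h_\tau$ and $(\tilde f,\tilde c)$ satisfy \eqref{special} for $f_\tau$, and put $h(s)=h_\tau(s+\tau)$. Then $h$ is admissible and $h(f^2)=h_\tau(f_\tau^2)$. Comparing the integrands in \eqref{Sh} term by term gives $\mc S_h(f)\geq\mc S_{h_\tau}(f_\tau)$. Also $h(0)\geq h_\tau(0)-\tau/2$. Using
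\[
\|\tilde f^2-f^2\|^2\leq2\|\tilde f^2-f_\tau^2\|^2+2\|f_\tau^2-f^2\|^2,
\]
we conclude that
\[
\mc E_\lambda(\tilde f,\tilde c)+\frac{1-\lambda}{16}\|\tilde f^2-f^2\|^2\leq2\pi n\,h(0)+\mc S_h(f)+\pi n\tau+\frac18\|f_\tau^2-f^2\|^2+\pi r_0^2 .
\]
The function $f_\tau^2-f^2=\min\{\tau,1-f^2\}$ tends to $0$ in $L^2(\C)$ as $\tau\to0$. So the last three terms add up to less than $\epsilon$ when $\tau$ and $r_0$ are small. \qed

\end{document}
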